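# Nakajima quiver schemes and Hilbert schemes of points on canonical surfaces are reduced

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Nakajima quiver scheme over $\mathbb C$ is reduced, hence normal, with no hypothesis on the quiver, the dimension vector or the parameters. We also prove that the Hilbert scheme of $n$ points on a surface with canonical singularities is reduced and normal for every $n$. This answers a question of Jelisiejew, previously settled for $n\le 7$. Finally, we determine the scheme-theoretic limit of the cornering embeddings of Bertsch and Gammelgaard. This gives generators for the nilradical of every orbifold Quot scheme of a Kleinian singularity, and we show that this nilradical can be nonzero.

## 1. Introduction

We work over $\mathbb C$. Quivers are finite and may have loops and multiple arrows.

### 1.1. Quiver schemes

Let $Q$ be a quiver with vertex set $Q_0$ and double $\overline Q$, and let $v\in\mathbb N^{Q_0}$. The group $GL(v)=\prod_i GL(v_i)$ acts on $\operatorname{Rep}(\overline Q,v)$ with moment map $\mu(x)=\sum_{a\in Q}[x_a,x_{a^*}]$. For $\lambda\in\mathbb C^{Q_0}$ and $\theta\in\mathbb Z^{Q_0}$ with $\theta\cdot v=0$, the *quiver scheme* is
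$$\mathfrak M_{\lambda,\theta}(Q,v)=\mu^{-1}(\lambda)/\!\!/_\theta\, GL(v),$$
where $\mu^{-1}(\lambda)$ is the scheme-theoretic fibre. Nakajima's framed quiver schemes are special cases [CB1, §1].

Crawley-Boevey's decomposition and normality theorems [CB2, CB3] concern the underlying reduced scheme. Whether the scheme itself is reduced has remained open; see [Zho, §1] and [BG, §§1, 3]. Reducedness was known in the following cases:

- dimension vectors of simple modules (Crawley-Boevey [CB1]), extended to stable modules by Bellamy and Schedler [BS];
- the vectors $(1,n\delta)$ and $n\delta$ for framed and unframed extended Dynkin quivers (Gan–Ginzburg [GG]; see also [CY, §3]);
- whenever $\mu$ is flat along the semistable part of $\mu^{-1}(\lambda)$ (Zhou [Zho]);
- Dynkin quivers with $\lambda=\theta=0$ (Bertsch–Gammelgaard [BG]).

The fibre $\mu^{-1}(0)$ itself can be nonreduced, already in type $D_4$ [BG].

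**Theorem A.** *For all $Q$, $v$, $\lambda$ and $\theta$, the scheme $\mathfrak M_{\lambda,\theta}(Q,v)$ is reduced. Consequently it is normal, with rational Gorenstein singularities.*

Good moduli spaces of objects in 2-Calabi–Yau categories are étale locally isomorphic to schemes $\mathfrak M_{0,0}(Q,v)$, by Davison [Da, §5]; see also [AS]. Theorem A therefore applies to them. In particular:

**Corollary 1.1.** *With their natural scheme structures, the following are normal for every Mukai vector:*

1. *moduli spaces of Gieseker semistable sheaves on a projective K3 or abelian surface, for any polarisation;*
2. *moduli spaces of $\sigma$-semistable objects on a projective K3 surface or in the Kuznetsov component of a cubic fourfold, for any $\sigma\in\operatorname{Stab}^\dagger$.*

Arbarello and Saccà [AS] proved (2) when $\sigma$ lies on no totally semistable wall.

### 1.2. Hilbert schemes

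Fogarty [Fo] proved that $\operatorname{Hilb}^n(S)$ is smooth when $S$ is a smooth surface. Suppose that $S$ has canonical (that is, ADE) singularities. Zheng [Zhe] proved that $\operatorname{Hilb}^n(S)$ is irreducible of dimension $2n$, and Jelisiejew [Je, Problem XIII] asked whether it is reduced.

Building on [CGGS1], Craw and Yamagishi [CY] proved that $\operatorname{Hilb}^n(S)_{\rm red}$ is normal with canonical singularities, and that $\operatorname{Hilb}^n(S)$ is reduced for $n\le7$. (The note [Cr] quotes reducedness for Kleinian singularities and all $n$ from an earlier preprint, but the later paper [CY] leaves this open.)

**Theorem B.** *Let $S$ be an irreducible quasi-projective surface with canonical singularities. For every $n$, the scheme $\operatorname{Hilb}^n(S)$ is reduced and normal, with rational Gorenstein singularities. The same holds for the Quot scheme $\operatorname{Quot}_S(L,n)$ of length $n$ quotients of any reflexive sheaf $L$ of rank one.*

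### 1.3. Cornering

Theorem B rests on a scheme-theoretic form of the cornering theorem of [BG]. Let $Q_0=H\sqcup K$ and $e=\sum_{i\in H}e_i$. Let $A=\mathbb CQ/\mathfrak a$, where $\mathfrak a$ is a homogeneous ideal contained in the span $\mathbb CQ_+$ of the paths of positive length. As in [BG], assume:

$(*)$ $A/(e)$ is isomorphic, as a graded $\mathbb C^K$-algebra, to the preprojective algebra of a disjoint union of ADE Dynkin quivers with vertex set $K$.

Put $B=eAe$ and fix $w\in\mathbb N^H$. For $u\in\mathbb N^K$, Bertsch and Gammelgaard show that $V\mapsto eV$ gives a closed embedding
$$\operatorname{Rep}(A,(w,u))/\!\!/GL(u)\hookrightarrow \operatorname{Rep}(B,w),\tag{1}$$
which is bijective on closed points for large $u$. They ask whether the induced bijections of moduli schemes are isomorphisms.

Write $[A,A]$ for the linear span of commutators. Let $\operatorname{Rep}^{\rm tr}(B,w)\subset\operatorname{Rep}(B,w)$ be the closed subscheme on which every element of $B\cap[A,A]$ has trace zero.

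**Theorem C.** *Assume $(*)$.*

1. *For all sufficiently large $u$, the map (1) is a $GL(w)$-equivariant isomorphism onto $\operatorname{Rep}^{\rm tr}(B,w)$.*
2. *The schemes $\operatorname{Rep}^{\rm tr}(B,w)$ and $\operatorname{Rep}(B,w)$ have the same closed points. They are equal for all $w$ if and only if $B/[B,B]\to A/[A,A]$ is injective.*

An explicit bound on $u$ is given in (4) below.

Now let $\Gamma\subset SL_2(\mathbb C)$ be finite. Let $Q_\Gamma$ be the associated extended Dynkin quiver, with vertex set $I$, extending vertex $0$, minimal imaginary root $\delta$ and preprojective algebra $\Pi$. Let $Q_\Gamma^\infty$ be obtained by adding a vertex $\infty$ and an arrow $b\colon\infty\to0$.

For $\emptyset\ne J\subset I$, put $e_J=\sum_{j\in J}e_j$ and $\Pi_J=e_J\Pi e_J$. For $\mathbf n\in\mathbb N^J$, the *orbifold Quot scheme* $\operatorname{Quot}_J^{\mathbf n}$ of [CGGS2] parametrises $\Pi_J$-module quotients $e_J\Pi e_0\to Z$ with $\dim Z=\mathbf n$. Define $\theta$ by
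$$\theta_j=1\ \ (j\in J),\qquad \theta_k=0\ \ (k\in I\setminus J),\qquad \theta_\infty=-\textstyle\sum_j n_j .$$

**Theorem D.** *The nilradical of $\operatorname{Quot}_J^{\mathbf n}$ is generated by the global functions $\operatorname{tr}(f|_Z)$ for $f\in\Pi_J\cap[\Pi,\Pi]$. Their zero scheme is isomorphic to $\mathfrak M_{0,\theta}(Q^\infty_\Gamma,(1,v))$ whenever $v|_J=\mathbf n$ and $v|_{I\setminus J}$ is sufficiently large.*

*If $J=\{j\}$ and $\delta_j=1$, these functions are all zero. For $J=\{0\}$ there is an isomorphism of schemes*
$$\operatorname{Hilb}^n(\mathbb C^2/\Gamma)\cong\mathfrak M_{0,\theta}(Q_\Gamma^\infty,(1,n\delta)).$$

The identification of the underlying reduced schemes was known [CGGS1, CGGS2, Cr, BG, CY]. Example 7.1 gives a nonreduced orbifold Quot scheme. So the question of [BG] has a negative answer in general and a positive answer for Hilbert schemes.

### 1.4. Method

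The main step is Proposition 4.2. At a vertex where the dimension is large, removing a vertex simple module does not change the quotient *as a scheme*. The corresponding statement for varieties is [CB2, Lemma 2.3], where it is credited to Maffei.

This allows us to run Crawley-Boevey's induction from [CB2] on schemes, which gives Theorem A. It also shows that the embeddings (1) stabilise as schemes. Their limit can then be computed one degree at a time, in the stable range of classical invariant theory.

## 2. Notation and quoted results

Paths are composed like functions, and $s(p)$ and $t(p)$ denote source and target. For a dimension vector $v$, put $V_i=\mathbb C^{v_i}$. For $r\in\mathbb CQ$, let $x_r$ be the matrix by which $r$ acts on the tautological representation over $\operatorname{Rep}(Q,v)$. If $A=\mathbb CQ/\mathfrak a$, then $\operatorname{Rep}(A,v)$ is the subscheme cut out by the entries of the $x_r$ with $r\in\mathfrak a$.

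We write $M_\theta(A,v)=\operatorname{Rep}(A,v)/\!\!/_\theta GL(v)$. Its closed points are the $\theta$-polystable modules [Ki]. Our convention is that proper nonzero submodules of a stable module have $\theta>0$.

The preprojective algebra is $\Pi(Q)=\mathbb C\overline Q/(\sum_a[a,a^*])$, so $\mu^{-1}(0)=\operatorname{Rep}(\Pi(Q),v)$. Let $\epsilon_i$ be the coordinate vectors, and put
$$N(Q,v)=\mathfrak M_{0,0}(Q,v),\qquad (v,\epsilon_i)=2v_i-\sum_{a\in\overline Q,\ t(a)=i}v_{s(a)}.$$
The quiver with one vertex and one loop counts as extended Dynkin, corresponding to $\Gamma=1$.

We use three standard facts without comment. Reductive quotients preserve closed embeddings. They also preserve reducedness. A closed embedding into a reduced scheme of finite type that is surjective on closed points is an isomorphism.

We also use the following published results.

**(R1)** [CB1, Theorems 1.2 and 8.1, with $\lambda=0$]. Suppose that $Q$ is connected and that $v_i>0$ and $(v,\epsilon_i)\le0$ for all $i$. Then $\mu^{-1}(0)$ is reduced, or one of the following holds.

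- **(I)** $Q$ is extended Dynkin and $v=m\delta$ with $m\geq 2$.
- **(II)** $Q_0=I'\sqcup I''$, and there is exactly one arrow between $I'$ and $I''$. It joins vertices $j\in I'$ and $k\in I''$ with $v_j=v_k=1$.
- **(III)** $Q_0=I'\sqcup I''$, and there is exactly one arrow between $I'$ and $I''$. It joins $j\in I'$ and $k\in I''$ with $v_j=1$. The full subquiver on $I''$ is extended Dynkin with extending vertex $k$, and $v|_{I''}=m\delta$ with $m\ge2$.

**(R2)** [GG, Theorems 1.1 and 1.6]. The scheme $\operatorname{Rep}(\Pi(Q_\Gamma^\infty),(1,m\delta))$ is reduced for all $\Gamma$ and $m$.

**(R3)** If $V$ is a finite-dimensional $\Pi(Q^\infty_\Gamma)$-module with $\dim V_\infty=1$ that is generated by $V_\infty$, then $b^*$ acts as zero. This is [Na, Proposition 2.8] combined with the McKay correspondence; see [BG, §6].

**(R4)** [CB3], [BS, Theorem 1.2]. If nonempty, $\mathfrak M_{0,\theta}(Q,v)_{\rm red}$ is a normal variety with symplectic singularities. Such singularities are rational and Gorenstein [Be].

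**(R5)** [MOV, Theorem 1.4]. In the preprojective algebra of a disjoint union of ADE Dynkin quivers, every element of positive degree is a sum of commutators.

## 3. Invariants at a set of vertices

In this section $Q$ is any quiver, $Q_0=H\sqcup K$ is any partition, and $e=\sum_{i\in H}e_i$. Fix $w\in\mathbb N^H$, let $u\in\mathbb N^K$ vary, and put $v=(w,u)$.

Call a path *primitive* if it has positive length, both its ends lie in $H$, and its intermediate vertices lie in $K$. Let $P$ be the polynomial ring on the following variables:

- a variable $T_c$ for each cycle $c$ of positive length that stays in $K$, taken up to rotation;
- the entries of a generic matrix $Y_p\colon V_{s(p)}\to V_{t(p)}$ for each primitive path $p$.

Grade $P$ by path length. It does not depend on $u$. Define a graded homomorphism
$$\pi_u\colon P\to\mathbb C[\operatorname{Rep}(Q,v)]^{GL(u)},\qquad T_c\mapsto\operatorname{tr}x_c,\quad Y_p\mapsto x_p .$$
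The next lemma is classical invariant theory [Pr, LP, Lus].

**Lemma 3.1.** *The map $\pi_u$ is surjective, and it is injective in degrees $d\le\min_k u_k$. If $u\le u'$, then $\ker\pi_{u'}\subset\ker\pi_u$.*

*Proof.* The degree $d$ part of $\mathbb C[\operatorname{Rep}(Q,v)]$ is the space of $S_d$-coinvariants of $(\operatorname{Rep}(Q,v)^*)^{\otimes d}$. Using the standard bases of the $V_i$ for $i\in H$, this tensor power becomes a direct sum of $GL(u)$-modules
$$\bigotimes_{k\in K}V_k^{\otimes a_k}\otimes(V_k^*)^{\otimes b_k},\qquad a_k,b_k\le d .$$
By Schur–Weyl duality their invariants are spanned by complete contractions. These contractions are linearly independent if all $u_k\ge d$.

A complete contraction is specified by an ordered list of $d$ arrows, a basis index at each end lying in $H$, and, for each $k\in K$, a matching of the targets at $k$ with the sources at $k$. The group $S_d$ permutes these data. Gluing arrows along the matchings identifies the orbits with the monomials of degree $d$ in $P$. This proves the first two claims.

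For the last claim, embed $\operatorname{Rep}(Q,(w,u))$ in $\operatorname{Rep}(Q,(w,u'))$ by extending all matrices by zero. Then $\pi_u$ is $\pi_{u'}$ followed by restriction. ∎

Every path of positive length from $H$ to $H$ factors uniquely into primitive paths. Hence $p\mapsto Y_p$ extends to an algebra homomorphism $r\mapsto Y_r$ from $e\,\mathbb CQ\,e$ to $\operatorname{End}(\bigoplus_{i\in H}V_i)\otimes P$.

Define a linear map $\tau\colon\mathbb CQ_+\to P$ on paths as follows:

- $\tau(p)=0$ if $p$ is not a cycle;
- $\tau(p)=T_p$ if $p$ is a cycle that stays in $K$;
- $\tau(p)=\operatorname{tr}Y_{p'}$ if $p$ is a cycle that meets $H$, where $p'$ is any rotation of $p$ based in $H$.

This is well defined and vanishes on $[\mathbb CQ,\mathbb CQ]$. We have $\pi_u(Y_r)=x_r$ and $\pi_u(\tau(r))=\operatorname{tr}x_r$.

Let $A=\mathbb CQ/\mathfrak a$ with $\mathfrak a\subset\mathbb CQ_+$. Put
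$$R_u=\mathbb C[\operatorname{Rep}(A,v)]^{GL(u)},\qquad R_\infty=P\big/\big(\tau(\mathfrak a),\ \text{entries of }Y_r\text{ for }r\in e\mathfrak ae\big).$$
Let $\mathfrak k_u\subset R_\infty$ be the image of $\ker\pi_u$. The next lemma is a reformulation of [CY, Theorem 2.3].

**Lemma 3.2.** *The map $\pi_u$ induces an isomorphism $R_\infty/\mathfrak k_u\cong R_u$. For $u\le u'$, the resulting surjection $R_{u'}\to R_u$ is induced by taking the direct sum with vertex simple modules.*

*Proof.* Write $\mathcal O=\mathbb C[\operatorname{Rep}(Q,v)]$, and let $\mathcal J\subset\mathcal O$ be the ideal of $\operatorname{Rep}(A,v)$. Then $R_u=\mathcal O^{GL(u)}/\mathcal J^{GL(u)}$. The relations defining $R_\infty$ map into $\mathcal J^{GL(u)}$. We must show that their images generate it.

For $r\in e_j\mathfrak ae_i$, adjoin to $Q$ a new arrow $z\colon i\to j$. Consider the functions on the enlarged representation space that are linear in $x_z$. The substitution $x_z\mapsto x_r$ maps them equivariantly onto the ideal of $\mathcal O$ generated by the entries of $x_r$. By reductivity, $\mathcal J^{GL(u)}$ is spanned by the images of the invariants linear in $x_z$, as $r$ varies.

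By Lemma 3.1, such an invariant is an $\mathcal O^{GL(u)}$-linear combination of traces of cycles and entries of primitive paths, each containing $z$ exactly once. Substituting $r$ for $z$ gives traces of elements of $\mathfrak a$ and entries of elements of $e\mathfrak ae$, as required.

The second statement follows from the last paragraph of the proof of Lemma 3.1. ∎

## 4. Removing a vertex simple module

The following lemma is related to the known equations of nilpotent orbit closures [We]. We give a direct proof. The ring is allowed to have nilpotents.

**Lemma 4.1.** *Let $R$ be a commutative $\mathbb C$-algebra, and let $X$ be a $d\times d$ matrix over $R$ with $X^2=0$ and $\operatorname{tr}X=0$. If $2m>d$, then all $m\times m$ minors of $X$ vanish.*

*Proof.* Let $\Lambda$ be the exterior algebra over $\mathbb C$ on $\xi_1,\dots,\xi_d,\eta_1,\dots,\eta_d$. Let $L$ be multiplication by $\sum_i\xi_i\eta_i$, and let $D=\sum_i\partial_{\eta_i}\partial_{\xi_i}$, using left derivatives. On $\Lambda^q$ we have $[L,D]=q-d$. So $L$ and $D$ generate an action of $\mathfrak{sl}_2$, in which $\Lambda^q$ has weight $q-d$ and $D$ is the lowering operator. Therefore $D$ is injective on $\Lambda^q$ for $q>d$, and also on $\Lambda^q\otimes_{\mathbb C}R$.

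Put $\omega_X=\sum_{i,j}X_{ij}\xi_i\eta_j\in\Lambda^2\otimes R$. Then $\partial_{\xi_i}\omega_X=\sum_jX_{ij}\eta_j$ and $\partial_{\eta_i}\omega_X=-\sum_lX_{li}\xi_l$. The Leibniz rule gives
$$D(\omega_X^m)=m\,(\operatorname{tr}X)\,\omega_X^{m-1}-m(m-1)\,\omega_{X^2}\,\omega_X^{m-2}=0 .$$
Since $2m>d$, it follows that $\omega_X^m=0$. The coefficients of $\omega_X^m$ are $\pm m!$ times the $m\times m$ minors of $X$. ∎

Let $A=\mathbb CQ/\mathfrak a$ with $\mathfrak a\subset\mathbb CQ_+$, and let $k$ be a vertex without loops. Put
$$W^{\rm in}=\bigoplus_{t(a)=k}V_{s(a)},\qquad W^{\rm out}=\bigoplus_{s(a)=k}V_{t(a)} .$$
The arrows at $k$ assemble into matrices $x^{\rm in}\colon W^{\rm in}\to V_k$ and $x^{\rm out}\colon V_k\to W^{\rm out}$.

Suppose that $r\in e_k\mathfrak ae_k$ is a linear combination of paths of length two. Then
$$x_r=x^{\rm in}\,\Phi\,x^{\rm out},$$
where $\Phi\colon W^{\rm out}\to W^{\rm in}$ is the constant matrix given by the coefficients of $r$.

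**Proposition 4.2.** *Suppose that*
$$2v_k>\dim W^{\rm in}+2\dim\ker\Phi.\tag{2}$$
*Then adding the vertex simple module at $k$ gives an isomorphism of schemes*
$$\operatorname{Rep}(A,v-\epsilon_k)/\!\!/GL(v_k-1)\ \xrightarrow{\ \sim\ }\ \operatorname{Rep}(A,v)/\!\!/GL(v_k),$$
*equivariant for $\prod_{i\ne k}GL(v_i)$.*

*Proof.* Apply §3 with $K=\{k\}$, and write $m=v_k$. There are no variables $T_c$. The primitive paths are the arrows not meeting $k$ and the paths of length two through $k$. The matrices $Y_p$ of the latter form one generic matrix $Y\colon W^{\rm in}\to W^{\rm out}$, with $\pi_m(Y)=x^{\rm out}x^{\rm in}$.

By the second fundamental theorem for vectors and covectors, $\ker\pi_{m-1}$ is generated by the $m\times m$ minors of $Y$. By Lemma 3.2, the kernel of $R_m\to R_{m-1}$ is generated by the images of these minors. We show that they vanish in $R_m$.

Over $R_m$, the square matrix $X=\Phi Y$ satisfies
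$$X^2=\Phi\,x^{\rm out}\,x_r\,x^{\rm in}=0,\qquad \operatorname{tr}X=\operatorname{tr}x_r=0 .$$
Put $\kappa=\dim\ker\Phi$. By (2) and Lemma 4.1, the minors of $X$ of size $m-\kappa$ vanish.

After constant invertible row operations on both matrices, $X$ is obtained from $Y$ by deleting $\kappa$ rows and appending zero rows. An $m\times m$ minor of $Y$ uses at least $m-\kappa$ of the undeleted rows. Laplace expansion along $m-\kappa$ of them shows that it vanishes. ∎

**Corollary 4.3.** *If $(v,\epsilon_k)>0$, then $N(Q,v)\cong N(Q,v-\epsilon_k)$ as schemes.*

*Proof.* The inequality forces $k$ to have no loops. For the preprojective relation at $k$, the matrix $\Phi$ is invertible. So (2) says exactly that $(v,\epsilon_k)>0$. Apply Proposition 4.2 and take the quotient by the remaining factors of $GL(v)$. ∎

## 5. Proof of Theorem A

### 5.1. The case $\lambda=\theta=0$

**Lemma 5.1.** *Suppose that $Q_0=I'\sqcup I''$ and that exactly one arrow joins $I'$ to $I''$. Let its ends be $j\in I'$ and $k\in I''$, and suppose that $v_j=1$. Let $Q'$ and $Q''_+$ be the full subquivers on $I'$ and $I''\cup\{j\}$. Then, as schemes,*
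$$N(Q,v)\cong N(Q',v|_{I'})\times N(Q''_+,\epsilon_j+v|_{I''}).$$

*Proof.* The scheme $\mu^{-1}(0)$ does not depend on the orientation, so we may take the arrow to be $b\colon j\to k$. Let $\mu'$ be the moment map of $Q'$. Then $\mu_i=\mu'_i$ for $i\in I'\setminus\{j\}$, and $\mu_j=\mu'_j-x_{b^*}x_b$.

Since $\sum_{i\in I'}\operatorname{tr}\mu_i'=0$ identically, the scalar $x_{b^*}x_b$ equals $-\sum_{i\in I'}\operatorname{tr}\mu_i$. The ideal of $\mu^{-1}(0)$ is therefore generated by the entries of $\mu'$, the scalar $x_{b^*}x_b$, and the entries of $\mu_i$ for $i\in I''$. In other words,
$$\mu^{-1}(0)=\operatorname{Rep}(\Pi(Q'),v|_{I'})\times\operatorname{Rep}(\Pi(Q''_+),\epsilon_j+v|_{I''}).$$

The group $GL(v|_{I''})$ acts only on the second factor. The group $GL(v|_{I'})$ acts on that factor through $GL(v_j)=\mathbb C^\times$, and this action agrees with an action of scalars in $GL(v|_{I''})$. Taking the quotient by $GL(v|_{I''})$ first gives the claim. ∎

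**Proposition 5.2.** *The scheme $N(Q,v)$ is reduced for all $Q$ and $v$.*

*Proof.* We use induction on $\sum_iv_i$, for all quivers at once. The case $v=0$ is trivial. Delete the vertices with $v_i=0$. A product of reduced $\mathbb C$-schemes is reduced, so we may assume that $Q$ is connected.

If $(v,\epsilon_k)>0$ for some $k$, we conclude by Corollary 4.3 and induction. Otherwise (R1) applies. If $\mu^{-1}(0)$ is reduced, so is its quotient. Three cases remain.

*Case (I).* Here $Q=Q_\Gamma$ and $v=m\delta$. This case is known [GG, CY], and we recall the argument. Setting $b=b^*=0$ gives a closed embedding
$$N(Q_\Gamma,m\delta)\hookrightarrow N(Q^\infty_\Gamma,(1,m\delta)),$$
whose target is reduced by (R2).

Let $V$ be a semisimple module representing a closed point of the target, and let $V'$ be its simple summand with $V'_\infty\neq0$. By (R3), $b^*$ vanishes on $V'$. So $\bigoplus_{i\ne\infty}V'_i$ is a proper submodule of $V'$, and hence is zero. Thus $b=b^*=0$ on $V$. The embedding is surjective on closed points, so it is an isomorphism.

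*Case (II).* Apply Lemma 5.1 to $Q$. Then apply it to $Q''_+$, with the partition $I''\sqcup\{j\}$ and with $k$ in the role of $j$. Writing $Q''$ for the full subquiver on $I''$, we obtain
$$N(Q,v)\cong N(Q',v|_{I'})\times N(Q'',v|_{I''})\times N(A_2,(1,1)).$$
The last factor is $\operatorname{Spec}\,(\mathbb C[x_b,x_{b^*}]/(x_bx_{b^*}))^{\mathbb C^\times}=\operatorname{Spec}\mathbb C$. The other two factors are reduced by induction.

*Case (III).* Lemma 5.1 gives
$$N(Q,v)\cong N(Q',v|_{I'})\times N(Q^\infty_\Gamma,(1,m\delta))$$
for some $\Gamma$. The first factor is reduced by induction, and the second by (R2). ∎

### 5.2. General parameters

The following local model is due to Crawley-Boevey [CB3, §4] and Bellamy–Schedler [BS]. Zhou [Zho, §2] observed that it holds for schemes. We include the argument because the scheme structure is essential here.

**Lemma 5.3.** *At every closed point, $\mathfrak M_{\lambda,\theta}(Q,v)$ is étale locally isomorphic, as a scheme, to some $N(\widehat Q,\hat v)$ at the origin.*

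*Proof.* Write $E=\operatorname{Rep}(\overline Q,v)$, with symplectic form $\omega$, and $G=GL(v)$, with Lie algebra $\mathfrak g$. Normalise $\omega$ so that $\langle\mu(y),\xi\rangle=\frac12\omega(\xi y,y)$. Represent the point by a polystable module $x=\bigoplus_\alpha x_\alpha^{\oplus\hat v_\alpha}$, with the $x_\alpha$ stable and pairwise nonisomorphic. Its stabiliser is $G_x=GL(\hat v)$.

The subspace $\mathfrak gx$ is isotropic, because $\mu$ is constant on $Gx$. By reductivity there are $G_x$-stable decompositions
$$\mathfrak g=\mathfrak g_x\oplus\mathfrak m,\qquad E=\mathfrak gx\oplus U\oplus W,$$
where $U$ is isotropic and dual to $\mathfrak gx$, and $W=(\mathfrak gx\oplus U)^\perp$.

The complex $\mathfrak g\to E\to\mathfrak g^*$, given by the action and by $d\mu_x$, splits according to pairs of summands of $x$. Its middle cohomology is $W$, so
$$W\cong\bigoplus_{\alpha,\beta}W_{\alpha\beta}\otimes\operatorname{Hom}(\mathbb C^{\hat v_\alpha},\mathbb C^{\hat v_\beta}).$$
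On this space $\omega$ is the trace pairing tensored with perfect pairings $W_{\alpha\beta}\times W_{\beta\alpha}\to\mathbb C$, which are alternating for $\alpha=\beta$. Choose dual bases for $\alpha\neq\beta$ and symplectic bases for $\alpha=\beta$. This identifies $W$ with the representation space of the double of a quiver $\widehat Q$, in dimension $\hat v$. Let $\hat\mu$ be its moment map.

Put $\Sigma=x+W+U$. For $y\in W$, $y'\in U$ and $\xi\in\mathfrak g_x$ we have
$$\langle\mu(x+y+y')-\lambda,\xi\rangle=\tfrac12\omega(\xi y,y)=\langle\hat\mu(y),\xi\rangle .$$
Consider the $G_x$-equivariant map
$$\psi\colon\Sigma\to W\oplus\mathfrak m^*,\qquad x+y+y'\mapsto\big(y,\ (\mu(x+y+y')-\lambda)|_{\mathfrak m}\big).$$
It is étale at $x$, because $\omega$ pairs $\mathfrak mx$ perfectly with $U$. By the previous formula, $\Sigma\cap\mu^{-1}(\lambda)=\psi^{-1}(\hat\mu^{-1}(0)\times\{0\})$ as schemes.

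Choose a semi-invariant $f$, of weight a positive multiple of $\theta$, with $f(x)\ne0$. Then $Gx$ is closed in the affine open set $E_f$. The map $G\times^{G_x}\Sigma_f\to E_f$ is étale at $[1,x]$ and injective on its orbit.

Apply Luna's fundamental lemma [Lun] to this map and to $\psi$. After shrinking, each of the two maps is the base change of an étale map of affine quotients. This property persists on restriction to any invariant closed subscheme of the target, because reductive invariants commute with base change. Hence both maps
$$\mathfrak M_{\lambda,\theta}(Q,v)\longleftarrow(\Sigma_f\cap\mu^{-1}(\lambda))/\!\!/G_x\longrightarrow\hat\mu^{-1}(0)/\!\!/G_x=N(\widehat Q,\hat v)$$
are étale at the image of $x$. ∎

Theorem A follows from Proposition 5.2, Lemma 5.3 and (R4). ∎

## 6. Proof of Theorem C

We use the notation of §3. We may assume $K\neq\emptyset$, since otherwise $B=A$. Under $(*)$, the algebra $B$ is finitely generated and $Ae$ is a finitely generated right $B$-module [BG, §5].

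The schemes in Theorem C do not depend on the presentation of $A$. Choose $Q$ so that its arrows form a basis of $A_1$, and so that the arrows within $K$ correspond under $(*)$ to those of the doubled Dynkin quiver. For each $k\in K$ there is then a quadratic relation $r_k\in e_k\mathfrak ae_k$ that is congruent modulo $(e)$ to the preprojective relation at $k$.

**Step 1: $R_u=R_\infty$ for large $u$.**

Fix $k\in K$. Split $W^{\rm in}$ and $W^{\rm out}$ according to whether the neighbouring vertex lies in $K$ or in $H$. The matrix $\Phi$ of $r_k$ is block diagonal. Its $K$-block is invertible, and its $H$-block $\Phi_H\colon W_H^{\rm out}\to W_H^{\rm in}$ does not depend on $u$. Put
$$c_k=\dim W^{\rm in}_H+2\dim\ker\Phi_H .$$

Let $C$ be the Cartan matrix of the Dynkin diagram on $K$. Condition (2) reads $(Cu)_k>c_k$, and it forces $u_k>0$. Proposition 4.2 and Lemma 3.2 give
$$(Cu)_k>c_k\quad\Longrightarrow\quad\mathfrak k_u=\mathfrak k_{u-\epsilon_k}.\tag{3}$$

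Now suppose that
$$u\ge C^{-1}c\tag{4}$$
componentwise. We claim that $\mathfrak k_u=0$.

Let $u'\in\mathbb N^K$ be arbitrary. Applying (3) repeatedly, we reach $u''\in\mathbb N^K$ with $\mathfrak k_{u''}=\mathfrak k_{u'}$ and $Cu''\le c$. The entries of $C^{-1}$ are nonnegative, so $u''\le C^{-1}c\le u$. Hence
$$\mathfrak k_u\subset\mathfrak k_{u''}=\mathfrak k_{u'}.$$
The ring $R_\infty$ is graded, because $\mathfrak a$ is homogeneous. By Lemma 3.1, $\mathfrak k_{u'}$ lies in degrees greater than $\min_ku'_k$. Since $u'$ was arbitrary, $\mathfrak k_u=0$.

**Step 2: $R_\infty=\mathbb C[\operatorname{Rep}^{\rm tr}(B,w)]$.**

Write $\mathcal O_B=\mathbb C[\operatorname{Rep}(B,w)]$. Since $B=e\,\mathbb CQ\,e/e\mathfrak ae$, this is the polynomial ring on the entries of the $Y_p$, modulo the entries of $Y_r$ for $r\in e\mathfrak ae$.

Let $\mathcal T$ be the linear span of the variables $T_c$. Write $\tau=\tau'+\tau''$, where $\tau'$ takes values in $\mathcal T$, and $\tau''$ collects the cycles meeting $H$ and is regarded as taking values in $\mathcal O_B$. Then
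$$R_\infty=\mathcal O_B[T_c]\big/\big(\tau'(r)+\tau''(r):r\in\mathfrak a\big).$$

Cycles up to rotation form a basis of $\mathbb CQ_+/[\mathbb CQ,\mathbb CQ]$. Therefore
$$\ker\tau'=[\mathbb CQ,\mathbb CQ]+e\,\mathbb CQ_+e .$$
This space contains every path of positive length that meets $H$. By $(*)$ and (R5), we have $\mathbb CQ_+=\mathfrak a+\ker\tau'$. So $\tau'\colon\mathfrak a\to\mathcal T$ is surjective. Choose a linear section $\sigma$, so that $\mathfrak a=\sigma(\mathcal T)\oplus(\mathfrak a\cap\ker\tau')$.

The relations coming from $\sigma(\mathcal T)$ read $T_c=-\tau''(\sigma T_c)$. They eliminate the variables $T_c$ and leave
$$R_\infty=\mathcal O_B\big/\big(\tau''(r):r\in\mathfrak a\cap\ker\tau'\big).$$

Write such an $r$ as $q+\tilde f$, with $q\in[\mathbb CQ,\mathbb CQ]$ and $\tilde f\in e\,\mathbb CQ_+e$. The image $f$ of $\tilde f$ in $B$ lies in $[A,A]$, and $\tau''(r)$ is the trace function of $f$. Conversely, every $f\in B\cap[A,A]$ arises in this way: subtract a lift of $f$ in $[\mathbb CQ,\mathbb CQ]$ from a lift in $e\,\mathbb CQ_+e$. This proves Step 2.

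The composite $\mathcal O_B\to R_\infty\to R_u$ sends $Y_p$ to $x_p$. It is therefore the $GL(w)$-equivariant map induced by $V\mapsto eV$. Steps 1 and 2 prove part (1).

**Step 3: proof of part (2).**

Let $M$ be a finite-dimensional $B$-module. As in [BG], $\widetilde M=Ae\otimes_BM$ is a finite-dimensional $A$-module with $e\widetilde M=M$. For $f\in B\cap[A,A]$ we get $\operatorname{tr}(f|_M)=\operatorname{tr}(f|_{\widetilde M})=0$. So the two schemes have the same closed points.

If $B\cap[A,A]=[B,B]$, the trace equations hold identically, and the two schemes are equal.

Conversely, let $f\in B\cap[A,A]$ with $f\notin[B,B]$. Then $f$ lies in the positive-degree part $B_+$. Present $B$ by a finite quiver on $H$ whose arrows map to homogeneous elements of positive degree. Apply §3 to this presentation, with all vertices in the role of $K$.

The ring $R_\infty$ for this presentation is $\operatorname{Sym}(B_+/[B,B])$. Grade it using the grading of $B$. Every arrow has degree at least one, so Lemmas 3.1 and 3.2 show that the kernel of
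$$\operatorname{Sym}(B_+/[B,B])\to\mathbb C[\operatorname{Rep}(B,w)]$$
lies in degrees greater than $\min_iw_i$. Hence the trace function of $f$ is nonzero for large $w$, and then $\operatorname{Rep}^{\rm tr}(B,w)\ne\operatorname{Rep}(B,w)$. ∎

## 7. Quot schemes and Hilbert schemes

Let $z_1,z_2$ be coordinates on $\mathbb C^2$. We use the Morita equivalence between $\Pi=\Pi(Q_\Gamma)$ and $\mathbb C[z_1,z_2]\rtimes\Gamma$ [CBH]. The vertices $j$ with $\delta_j=1$ correspond to the one-dimensional representations of $\Gamma$. For such $j$ we have $e_j\Pi e_j=\mathbb C[z_1,z_2]^\Gamma$, and the modules $e_j\Pi e_0$ are exactly the modules of semi-invariants of $\Gamma$.

### 7.1. Proof of Theorem D

Put
$$A=\Pi(Q^\infty_\Gamma)/(b^*),\qquad H=\{\infty\}\cup J,\qquad K=I\setminus J,\qquad w=(1,\mathbf n).$$
A proper full subquiver of an extended Dynkin quiver is a disjoint union of Dynkin quivers. So $(*)$ holds.

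A $B$-module of dimension $w$ is a $\Pi_J$-module $Z$ together with a homomorphism $e_J\Pi e_0\to Z$. It is $\theta$-semistable exactly when this homomorphism is surjective. This gives an isomorphism of schemes $M_\theta(B,w)\cong\operatorname{Quot}_J^{\mathbf n}$ [CGGS2, Proposition 4.2].

We have $A=\mathbb Ce_\infty\oplus\Pi e_0b\oplus\Pi$. Hence
$$B\cap[A,A]=e_J\Pi e_0b\ \oplus\ \big(\Pi_J\cap[\Pi,\Pi]\big).$$
Elements of the first summand have identically zero trace. Let $\mathcal Z\subset\operatorname{Quot}^{\mathbf n}_J$ be the zero scheme of the traces of elements of the second summand.

Since $\theta$ vanishes on $K$, we may form $M_\theta(A,(1,v))$ by first taking the affine quotient by $GL(v|_K)$. The trace functions are invariant, so imposing their vanishing commutes with the remaining GIT quotient. Theorem C therefore gives
$$\mathcal Z\cong M_\theta(A,(1,v))$$
whenever $u=v|_K$ satisfies (4). It also shows that $\mathcal Z$ contains every closed point of $\operatorname{Quot}_J^{\mathbf n}$.

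Next, setting $b^*=0$ gives a closed embedding
$$M_\theta(A,(1,v))\hookrightarrow\mathfrak M_{0,\theta}(Q_\Gamma^\infty,(1,v)).\tag{5}$$
As in [BG, §6], it is surjective on closed points. Indeed, let $V$ be polystable, and let $V'$ be its stable summand with $V'_\infty\ne0$. Let $V''\subset V'$ be the submodule generated by $V'_\infty$. Then $\theta(V'')=-\theta(V'/V'')\le0$, so $V''=V'$ by stability. By (R3), $b^*$ vanishes on $V'$, and hence on $V$.

The target of (5) is reduced by Theorem A, so (5) is an isomorphism. Thus $\mathcal Z$ is reduced, and therefore $\mathcal Z=(\operatorname{Quot}_J^{\mathbf n})_{\rm red}$. This proves the first paragraph of Theorem D.

Now let $J=\{j\}$ with $\delta_j=1$, so that $\Pi_J=\mathbb C[z_1,z_2]^\Gamma$. For $p\in\mathbb C^2\setminus\{0\}$, the functions on the free orbit $\Gamma p$ correspond to a $\Pi$-module of dimension $\delta$. An element $f\in\Pi_J$ has trace $f(p)$ on this module. If $f\in[\Pi,\Pi]$, then $f(p)=0$ for all such $p$, so $f=0$. Hence $\Pi_J\cap[\Pi,\Pi]=0$, and $\mathcal Z=\operatorname{Quot}_J^{\mathbf n}$.

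Finally, for $J=\{0\}$ the Quot scheme is $\operatorname{Hilb}^n(\mathbb C^2/\Gamma)$. In this case each $\Phi_H$ is invertible, and $c_k$ is $n$ times the number of edges between $0$ and $k$. Since $(\delta,\epsilon_k)=0$, this says that $c=C(n\delta|_K)$. So $v=n\delta$ satisfies (4). ∎

**Example 7.1 (a nonreduced orbifold Quot scheme).** Let $\Gamma=\mathbb Z/4$ act with weights $(1,-1)$. Take $J=\{0,2\}$ and $(n_0,n_2)=(1,0)$. In any family of quotients we have $e_2Z=0$. So the Quot scheme parametrises length one quotients of the algebra
$$\Pi_J/(e_2)=e_0\Pi e_0\big/e_0\Pi e_2\Pi e_0 .$$
The semi-invariants of weight $2$ are generated by $z_1^2$ and $z_2^2$. This algebra is therefore
$$\mathbb C[z_1^4,\,z_1z_2,\,z_2^4]\big/(z_1^4,\,z_1^2z_2^2,\,z_2^4)\cong\mathbb C[\varepsilon]/(\varepsilon^2),\qquad\varepsilon=z_1z_2 .$$
Thus $\operatorname{Quot}_J^{(1,0)}\cong\operatorname{Spec}\mathbb C[\varepsilon]/(\varepsilon^2)$. By Theorem A it is not isomorphic to any Nakajima quiver scheme. The cornering bijection of [BG] is here the inclusion of the reduced point.

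### 7.2. Proof of Theorem B

Let $L\to Z$ be a closed point of $\operatorname{Quot}_S(L,n)$, and write $Z=\bigoplus_pZ_p$ according to its support. A deformation of this quotient over a local Artin ring splits in the same way. So its deformation functor is the product of the deformation functors of the quotients $\widehat L_p\to Z_p$ of $\widehat{\mathcal O}_{S,p}$-modules. For Hilbert schemes this reduction is also used in [CY].

We have $\widehat{\mathcal O}_{S,p}\cong\mathbb C[[z_1,z_2]]^{\Gamma_p}$ for a finite, possibly trivial, subgroup $\Gamma_p\subset SL_2(\mathbb C)$. Every reflexive module of rank one over this ring is a module of semi-invariants. Hence $\widehat L_p$ is the completion of some $e_j\Pi e_0$ with $\delta_j=1$.

The complete local ring of $\operatorname{Quot}_S(L,n)$ at our point is therefore a complete local ring of a product of schemes $\operatorname{Quot}^{n_p}_{\{j\}}$ with $\delta_j=1$. By Theorem D this product is a product of quiver schemes, and so is the quiver scheme of a disjoint union of quivers. By Artin approximation, the isomorphism of complete local rings gives a common étale neighbourhood.

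Theorem A now shows that $\operatorname{Quot}_S(L,n)$ is reduced and normal, with rational Gorenstein singularities. The Hilbert scheme is the case $L=\mathcal O_S$. ∎

Reducedness has the following consequence for degenerations.

**Corollary 7.2.** *Let $\mathcal S\to T$ be a flat quasi-projective morphism to a smooth curve, whose fibres are irreducible surfaces with canonical singularities. Then $\mathcal H=\operatorname{Hilb}^n(\mathcal S/T)$ is flat over $T$.*

*Proof.* Let $\mathcal N\subset\mathcal O_{\mathcal H}$ be the $\mathcal O_T$-torsion subsheaf. The quotient $\mathcal O_{\mathcal H}/\mathcal N$ is flat over $T$. So $\mathcal N|_{\mathcal H_t}$ injects into $\mathcal O_{\mathcal H_t}$ for every closed point $t$.

The map $\mathcal H\to T$ is smooth at subschemes consisting of $n$ distinct smooth points of a fibre, so $\mathcal N$ vanishes there. The fibre $\mathcal H_t$ is integral, by Theorem B and [Zhe]. Hence $\mathcal N|_{\mathcal H_t}=0$ for all $t$, and $\mathcal N=0$ by Nakayama's lemma. ∎
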